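\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\e}{\varepsilon}

\begin{document}

\title{On the existence of Yang-Mills connections in dimension five}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $P$ be an $SU(2)$-bundle over a closed Riemannian manifold $(M,g)$ of dimension $n$. The Yang-Mills connections on $P$ are the critical points of the energy
\[E[A]=\frac12\int_M|F_A|^2,\]
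that is, the solutions of $D_A^*F_A=0$. The existence problem asks whether a given bundle carries a smooth solution.

For $n\le3$ one can minimize $E$, by the compactness theorem of K. Uhlenbeck \cite{Uh}. For $n=4$ a minimizing sequence may converge on a different bundle \cite{Se}, but many bundles are covered by the work of C. H. Taubes \cite{Ta1}. For $n\ge5$ the problem is supercritical. Variational methods give solutions with singularities \cite{PR}, and energy can concentrate in codimension $4$ \cite{Ti}. The known smooth solutions rely on special holonomy \cite{UY,Wa}, on symmetry \cite{Ga}, or on a metric chosen for the purpose. In the last direction, M. Katagiri \cite{Ka} showed that every bundle has a Yang-Mills connection after a conformal change of the metric. This change need not be small, and the solution need not survive a perturbation of the metric.

We solve the existence problem in dimension $5$ for an open and dense set of metrics. There is no topological assumption beyond orientability.

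\begin{theorem}\label{main}
Let $M$ be a closed, connected, oriented manifold of dimension $5$, let $P$ be any $SU(2)$-bundle over $M$, and let $E_0>0$. There is a set $\mathcal O$ of smooth metrics on $M$, open in the $C^1$ topology, with the following properties.

(i) For every $g\in\mathcal O$, the bundle $P$ carries a smooth irreducible Yang-Mills connection of energy greater than $E_0$.

(ii) The set $\mathcal O$ is dense in the $C^1$ topology.

(iii) Every metric of negative sectional curvature is a $C^\infty$ limit of metrics in $\mathcal O$.
\end{theorem}

\begin{corollary}\label{cor}
For a $C^\infty$-generic metric of negative sectional curvature on $M$, every $SU(2)$-bundle carries smooth irreducible Yang-Mills connections of arbitrarily large energy. Moreover, every principal bundle whose structure group is compact, connected and simply connected carries a smooth Yang-Mills connection.
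\end{corollary}

We do not obtain solutions for every metric, and outside the negatively curved case we do not obtain density in the $C^\infty$ topology.

Our solutions consist of instantons of size $\e$ placed along a closed geodesic $\gamma$. S. Brendle \cite{Br} studied such configurations along minimal submanifolds of codimension $4$, assuming $H^1(M)=0$, and reduced the Yang-Mills equations to a balancing condition. For a geodesic, the size and phase of the instantons form a quaternion $\psi(s)$, and the leading part of his condition reads
\[\nabla^2\psi+\tfrac14\Ric(\dot\gamma,\dot\gamma)\,\psi=0.\]
Generically this linear equation has only the zero solution, and in negative curvature this is always so.

We overcome this by using a geodesic which almost crosses itself. If two branches pass at distance $\delta$, their instantons attract with an energy of order $\e^4\delta^{-3}$. For $\e=\delta^{3/2}$, this adds cubic point sources to the equation for $\psi$, and the resulting nonlinear equation has a solution which is stable under perturbation. The crossings also remove the obstruction coming from $H^1(M)$. Each of them closes up a loop, and holonomy around this loop costs energy.

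In Section 2, we collect some facts on the basic instanton and compute the interaction of two lines of instantons. In Section 3, we define admissible geodesics and state the glueing result. Section 4 describes the approximate solutions. Sections 5 and 6 solve the Yang-Mills equations modulo the approximate kernel. In Section 7, we solve the balancing condition and minimize over the harmonic $1$-forms. In Section 8, we produce admissible geodesics by perturbing the metric, and deduce Theorem \ref{main}.

The fibrewise reduction in Sections 5 and 6 follows the scheme of \cite{Br}, in different function spaces. The dipole interaction of instantons in dimension $4$ goes back to C. Callan, R. Dashen and D. Gross \cite{CDG} and to Taubes \cite{Ta2}; see \cite{WY} for recent work. In Section 8 we use a controllability theorem of C. Lobry \cite{Lo}, and a version of M. Brin's transitivity group \cite{Bn}.

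\section{The basic instanton on $\R^4$}

We identify $\R^4$ with $\HH$ and $SU(2)$ with the unit quaternions. The Lie algebra $\g=\im\HH$ carries the Euclidean norm. For $z=(x,\psi)\in\HH\times(\HH\setminus\{0\})$, put $U_z(y)=\psi(y-x)^{-1}$ and
\[I_z=\frac{\im(U_z\,d\bar U_z)}{1+|U_z|^2}=\frac{\iota_{y-x}\,\mu(\psi)}{|y-x|^2(|y-x|^2+|\psi|^2)},\]
where
\[\mu(\psi)=\psi\big((dy^{01}-dy^{23})\,i+(dy^{02}-dy^{31})\,j+(dy^{03}-dy^{12})\,k\big)\bar\psi.\]
The gauge transformation $U_z/|U_z|$ removes the singularity at $x$. The curvature $F$ of $I_z$ is self-dual, with $|F|^2=24|\psi|^4(|\psi|^2+|y-x|^2)^{-4}$. In particular, the energy is $2\pi^2$.

To a variation $\dot z=(\dot x,\dot\psi)$ we associate the $1$-form
\[Z=-F\big(\dot x+(y-x)\psi^{-1}\dot\psi,\,\cdot\,\big)=\dot I_z-D\Big(\frac{\im(U_z\dot{\bar U}_z)}{1+|U_z|^2}\Big).\]
At infinity,
\begin{equation}\label{Zexp}
Z=|y|^{-4}\iota_y\dot\mu-d\big(|y|^{-2}\im(\psi\dot{\bar\psi})\big)+O(|y|^{-4}).
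\end{equation}
We have $|\iota_YF|^2=\frac12|Y|^2|F|^2$ and $\int|y-x|^2|F|^2=8\pi^2|\psi|^2$. Hence, for every quadratic form $R$,
\begin{equation}\label{moments}
\begin{aligned}
\frac12\int|Z|^2&=\pi^2|\dot x|^2+2\pi^2|\dot\psi|^2,\\
\frac14\int R(y,y)|F|^2&=\pi^2R(x,x)+\frac{\pi^2}2(\operatorname{tr}R)|\psi|^2.
\end{aligned}
\end{equation}

For any connection $A$, let $L_A$ be the linearization of $D_A^*F_A$, and let $\LL_A=L_A+D_AD_A^*$. The Weitzenb\"ock formula expresses $\LL_A$ as $\nabla_A^*\nabla_A+\Ric$ plus an algebraic term which is linear in $F_A$.

\begin{lemma}\label{ker}
The forms $Z$ satisfy $L_{I_z}Z=0$ and $D^*Z=0$. Let $\|a\|^2=\int|\nabla a|^2+(1+|y|)^{-2}|a|^2$. Then, locally uniformly in $z$,
\[\int\langle\LL_{I_z}a,a\rangle\ge c\,\inf_Z\|a-Z\|^2.\]
\end{lemma}

\textbf{Proof.} The operator $\LL_{I_z}$ is nonnegative, and its kernel among forms of decay $O(|y|^{-1-\nu})$, $0<\nu<1$, consists of the forms $Z$, which are coclosed; see \cite[Section 2]{Br}. Since $F=O(|y|^{-4})$, Kato's inequality shows that a kernel element of finite norm is $O(|y|^{-2})$. By the inequalities of Kato and Hardy, $\int|\nabla a|^2$ is equivalent to $\|a\|^2$. The curvature term is a compact perturbation, and the estimate follows. \qed

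\begin{lemma}\label{pair}
Let $\varphi$ be a function which vanishes near $x$ and equals $1$ near infinity. Let $\sigma\in\g$, and let $\beta$ be a $\g$-valued $1$-form with affine coefficients. Then
\[\int\langle D(\varphi\sigma),Z\rangle=-4\pi^2\langle\sigma\psi,\dot\psi\rangle,\qquad\int\langle L_{I_z}(\varphi\beta),Z\rangle=-2\pi^2\langle\dot\mu,d\beta\rangle.\]
\end{lemma}

\textbf{Proof.} Both integrals reduce to boundary terms at infinity. The first is $\lim\oint\langle Z(n),\sigma\rangle$, which is evaluated by (\ref{Zexp}). For the second, let $\alpha=|y|^{-4}\iota_y\mu$ with $\mu$ constant, so that $d^*d\alpha=0$ and $\iota_yd\alpha=-2\alpha$. On every sphere about the origin,
\begin{equation}\label{flux}
\oint\langle\iota_nd\alpha,\beta\rangle-\langle\iota_nd\beta,\alpha\rangle=-2\pi^2\langle\mu,d\beta\rangle.
\end{equation}
Indeed, an exact form contributes nothing, so we may take $\beta=\frac12\iota_yd\beta$, and the mean of $\langle\iota_n\mu,\iota_nd\beta\rangle$ is $\frac12\langle\mu,d\beta\rangle$. The second term in (\ref{Zexp}) is closed and radial, so it does not contribute. The remaining terms vanish in the limit; for the exact part of $\beta$ one uses $d^*dZ=O(|y|^{-7})$. \qed

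\medskip
Let $\mathbf e=(t,e_0,e_1,e_2,e_3)$ be an oriented orthonormal frame in dimension $5$. We define a second frame by
\begin{equation}\label{cross}
\mathbf e'=(t',e_0',e_1',e_2',e_3')=(e_0,-t,e_1,-e_2,-e_3).
\end{equation}
In $\R^5$, consider the lines $\R t$ and $\varrho e_1+\R t'$, with normal coordinates $y$ and $y'$ given by the two frames. For $w\in\HH$, put
\[K(w)=2w_0^2-w_2^2-w_3^2.\]

\begin{lemma}\label{lines}
Let $\alpha=|y|^{-4}\iota_y\mu(\psi)$ and $\alpha'=|y'|^{-4}\iota_{y'}\mu'(\psi')$, where $\mu'$ is formed with $y'$. Then
\[\int_{\R t}\langle\mu(\psi),d\alpha'\rangle=\int_{\varrho e_1+\R t'}\langle\mu'(\psi'),d\alpha\rangle=\pi\varrho^{-3}K(\bar\psi\psi').\]
\end{lemma}

\textbf{Proof.} We have $\langle\mu,d\alpha'\rangle=-\frac12\sum_{a,c}\partial_a\partial_c|y'|^{-2}\,\langle\iota_a\mu,\iota_c\mu'\rangle$. The integral of $|y'|^{-2}$ along a line parallel to $t$ is $\pi/|\xi|$, where $\xi$ is the component of $y'$ in the span of $e_1,e_2,e_3$. At $\xi=\pm\varrho e_1$, the Hessian of $1/|\xi|$ is $\varrho^{-3}\operatorname{diag}(2,-1,-1)$. Put $w=\bar\psi\psi'$. Using (\ref{cross}) and $e_0\perp e_0'$, we find that the first integral equals
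\[\frac{\pi}{2\varrho^3}\big(2\langle i,wi\bar w\rangle+\langle j,wj\bar w\rangle+\langle k,wk\bar w\rangle\big)=\frac{\pi}{\varrho^3}K(w).\]
The computation is symmetric in the two lines. \qed

\section{Geodesics with double points}

Let $FM$ be the bundle of oriented orthonormal frames of $M$. A \emph{framed curve} is a unit speed curve $\gamma$ with a lift $\mathbf e$ to $FM$ whose first vector is $\dot\gamma$. Its \emph{defect} is the $\mathfrak{so}(5)$-valued function $\mathbf e^{-1}\nabla_{\dot\gamma}\mathbf e$. The defect vanishes if and only if $\gamma$ is a geodesic with a parallel frame. We use Fermi coordinates $(s,y)\mapsto\exp_{\gamma(s)}(\sum y_ae_a)$, and write $R(y,y)=\langle R(y,\dot\gamma)\dot\gamma,y\rangle$.

A closed framed curve is \emph{admissible} if the following conditions hold.
\begin{itemize}
\item[(a)] The defect vanishes, and $R(y,y)<0$ for $y\neq0$.
\item[(b)] The self-intersections are $m\ge1$ double points $\gamma(s_j)=\gamma(s_j')$, at which $\mathbf e(s_j)$ and $\mathbf e(s_j')$ are related by (\ref{cross}).
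\item[(c)] The loops $\gamma|_{[s_j,s_j']}$ span $H_1(M;\R)$.
\end{itemize}

\begin{lemma}\label{straight}
Suppose that the defect of a framed curve is supported in arcs over which the tube of radius $\varrho$ is embedded and meets the curve only in its axis. Then the defect vanishes for a metric $g'$ which equals $g$ outside these tubes and along the curve. If $\varrho$ is small enough, $\|g'-g\|_{C^1}$ is at most $C$ times the supremum of the defect. If the defect has $C^{k+1}$ norm $\eta\le1$, then $\|g'-g\|_{C^k}\le C_k\varrho^{-k}\eta$.
\end{lemma}

\textbf{Proof.} We have $g=ds^2+|dy|^2+g_1+O(|y|^2)$, where $g_1$ is linear in $y$ and in the defect. Put $g'=g-\chi(|y|/\varrho)\,g_1$. Here and below, $\chi$ is a cut-off function with $\chi=1$ on $[0,\frac12]$ and $\chi=0$ on $[1,\infty)$. The Christoffel symbols of $g'$ vanish on the curve, and the estimates follow by differentiation. \qed

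\medskip
In particular, we can \emph{separate} the branches of a geodesic at a self-intersection. We replace one branch by a nearby geodesic arc with a parallel frame, reconnect it away from the self-intersections, and apply Lemma \ref{straight}. The new metric depends smoothly on the displacement.

An embedded closed framed curve defines an $SU(2)$-bundle $P_\gamma$. It is the pull-back of the instanton bundle on $S^4$ under the Pontryagin-Thom map.

\begin{lemma}\label{bundles}
Every $SU(2)$-bundle over $M$ is of the form $P_\gamma$, and $P_\gamma$ depends only on the class of $\mathbf e$ in $H_1(FM;\mathbb Z)$.
\end{lemma}

\textbf{Proof.} The $7$-skeleton of $\HH P^\infty$ is $S^4$. Hence bundles correspond to framed cobordism classes of closed $1$-manifolds in $M$, and every class has a connected representative. Two homologous loops in $FM$ bound a connected oriented surface in $FM\times[0,1]$. By general position, it projects to an embedded surface $\Sigma\subset M\times[0,1]$. The natural framing of $T\Sigma$ along the boundary extends stably, since the Euler characteristic of $\Sigma$ is even. The sum of the tangent and normal framings extends as well. The only obstruction lies in $\pi_1(SO(4))=\mathbb Z_2$ and is stable, so the normal framing extends. \qed

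\medskip
Thus $P_\gamma$ is defined for every closed framed curve. The following result is proved in Sections 4--7.

\begin{theorem}\label{glue}
Let $\gamma$ be an admissible geodesic of length $\ell$ for the metric $g$. Every $C^\infty$ neighborhood of $g$ contains a metric $g_*$ such that, for all smooth metrics sufficiently $C^1$-close to $g_*$, the bundle $P_\gamma$ carries a smooth irreducible Yang-Mills connection with $|E-2\pi^2\ell|<1$.
\end{theorem}

We first study the limiting variational problem. Let $V=-\frac14\Ric(\dot\gamma,\dot\gamma)>0$. Given $\kappa_1,\dots,\kappa_m>0$, define for real periodic functions $\lambda$
\[\mathcal U(\lambda)=\int(\lambda'^2+V\lambda^2)\,ds-2\sum_j\kappa_j\,\lambda(s_j)^2\lambda(s_j')^2.\]

\begin{lemma}\label{model}
For almost every $\kappa$, the functional $\mathcal U$ has a positive nondegenerate critical point $\lambda_0\in H^1$.
\end{lemma}

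\textbf{Proof.} Maximize the quartic term subject to $\int(\lambda'^2+V\lambda^2)=1$. A nonnegative maximizer is positive by the maximum principle, and a multiple of it is a critical point.

By Sard's theorem, it suffices to show that $(\lambda,\kappa)\mapsto\nabla\mathcal U$ has surjective derivative at each positive critical point. An element $\dot\lambda$ of the cokernel lies in the kernel of the Hessian, and $\dot\lambda(s_j)\lambda(s_j')+\lambda(s_j)\dot\lambda(s_j')=0$ for all $j$. Hence $\dot\lambda(s_j)\dot\lambda(s_j')\le0$, and the Hessian at $\dot\lambda$ is at least $2\int(\dot\lambda'^2+V\dot\lambda^2)$. This forces $\dot\lambda=0$. \qed

\medskip
Fix such a $\kappa$. Let $B$ be a $\g$-valued $1$-form, and write $\nabla\psi=\psi'+B(\dot\gamma)\psi$. For periodic maps $q=(v,\psi)$ into $\HH\times\HH$, put
\begin{align*}
\mathcal Q_B(q)&=\pi^2\int\big(|v'|^2-R(v,v)+2|\nabla\psi|^2+2V|\psi|^2\big)\,ds,\\
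\mathcal W_B(q)&=\mathcal Q_B(q)-2\pi^2\sum_j\kappa_j\,K\big(\bar\psi(s_j)\psi(s_j')\big).
\end{align*}
Writing $\psi=\lambda\theta$ with $\lambda>0$ and $|\theta|=1$, we obtain
\begin{equation}\label{split}
\begin{aligned}
\frac{\mathcal W_B(q)}{2\pi^2}={}&\mathcal U(\lambda)+\frac12\int\big(|v'|^2-R(v,v)\big)+\int\lambda^2|\nabla\theta|^2\\
&+\sum_j\kappa_j\,\lambda(s_j)^2\lambda(s_j')^2\big(2-K(\bar\theta(s_j)\theta(s_j'))\big).
\end{aligned}
\end{equation}
For $|w|=1$ we have $2-K(w)=2w_1^2+3w_2^2+3w_3^2$. Therefore $q_0=(0,\lambda_0)$ is a critical point of $\mathcal W_0$, and the kernel of its Hessian is $\{(0,\sigma\lambda_0):\sigma\in\g\}$.

\section{The approximate solutions}

Let $\delta>0$ be small, and put
\[\e=\delta^{3/2}.\]
At the $j$-th double point, we separate the branches by the distance $(\pi/\kappa_j)^{1/3}\delta$ in the direction $e_1$. This gives a metric $g_\delta$ and an embedded geodesic with a parallel frame. These objects and the corresponding $\lambda_0$ depend smoothly on $\delta\ge0$. We work with them from now on, and suppress $\delta$ in the notation.

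The tube $\{|y|\le r_0\}$ of small fixed radius is immersed, with two sheets near each crossing and one elsewhere. On the sheet $i$ put $r_i=\e+|y|$, and let $r=\e+\dist(\cdot,\gamma)$. Choose a smooth function $\rho(s)$ which is comparable to $\delta+\dist(s,\{s_j,s_j'\}_j)$ and satisfies $|\rho'|+\rho|\rho''|\le C$. We take it so small that the tube $\mathcal T=\{|y|\le\rho(s)\}$ is embedded, and that $r_2$ is comparable to $\rho$ on the part of $\mathcal T$ around sheet $1$. Let $\varphi_i=1-\chi(|y|/4\e)$ on the sheet $i$, and let $\varphi$ be the product of these functions.

We fix a large exponent $p$. In Sections 4--7, the notations $X\lesssim Y$ and $X=O(Y)$ mean $|X|\le C\delta^{-k/p}Y$, where $k$ is independent of $p$. This absorbs logarithms. We take $p$ so large that all losses $k/p$ are below $1/1000$. For functions of $s$, we define
\[\|c\|_*=\|c\|_{L^1}+\delta\|c\|_{L^p},\qquad\|q\|=\|q\|_{C^0}+\|q''\|_*.\]
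Note that $\|q\|_{C^1}\le C\|q\|$, and that $\|\rho^{-k}\|_*\lesssim\delta^{1-k}$ for $k\ge1$.

We begin with the connection away from $\gamma$. Let $\mathcal H$ be the space of $\g$-valued harmonic $1$-forms.

\begin{lemma}\label{back}
There are $SU(2)$-equivariant polynomial maps $b\mapsto B_b\in\Omega^1(M;\g)$ and $b\mapsto h_b\in\mathcal H$ on $\mathcal H$, with $B_b-b$ and $h_b$ vanishing to second order, such that
\begin{equation}\label{centre}
D_{B_b}^*F_{B_b}+D_{B_b}u_b=H_bh_b+\text{(terms of degree at least $40$ in $b$)}.
\end{equation}
Here $u_b=d^*B_b$, and $H_b$ is the derivative of $b\mapsto B_b$. For small $b$, the number $m_b=\|F_{B_b}\|_{L^2}+|b|^{40}$ satisfies
\[\|F_{B_b}\|_{C^3}+\|u_b\|_{C^3}+|h_b|\le Cm_b\le C|b|^2.\]
\end{lemma}

\textbf{Proof.} In degree $k\ge2$, equation (\ref{centre}) prescribes $(d^*d+dd^*)B^{(k)}-h^{(k)}$ in terms of lower degrees. There is a unique solution with $B^{(k)}\perp\mathcal H$, and it is equivariant.

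Apply $D_{B_b}^*$ to (\ref{centre}). Since $u_b$ has mean zero, we get $\|u_b\|_{C^k}\le C_k(|b||h_b|+|b|^{40})$. Pairing (\ref{centre}) with $h_b$ then gives $|h_b|\le Cm_b$. The bound on the curvature follows from (\ref{centre}), the Bianchi identity and elliptic estimates. \qed

\medskip
The glueing data are triples $(q,\sigma,b)$, with $q\in W^{2,p}$, $\sigma\in\g$ and $b\in\mathcal H$, such that
\[\|q\|\le C_0,\qquad\|q-q_0\|_{C^0}+|\sigma|\le2\delta^{1/16},\qquad|b|\le\delta^{1/8},\]
where $C_0$ is a large constant. Write $B=B_b$, and regard $\psi$ as a section of the quaternionic line bundle with connection $B$.

Over a piece of the tube, we use an \emph{adapted gauge}, obtained by $B$-parallel transport first along $\gamma$ and then radially. In this gauge, $B$ vanishes on $\gamma$ and has $C^2$ norm at most $Cm_b$. With $U(s,y)=U_{\e q(s)}(y)$, put
\[\alpha=\chi(|y|/r_0)\,\frac{\im(U\,d\bar U)}{1+|U|^2}-\chi(|y|/4\e)\,B,\]
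where $d$ now includes the variable $s$. Two adapted gauges differ by a constant, so $\alpha$ is well defined on the tube. Let $\alpha_i$ be its value on the sheet $i$, expressed in the original gauge, and define
\[A=B+\varphi_2\alpha_1+\varphi_1\alpha_2.\]
If a sheet is absent, we set $\alpha_i=0$ and $\varphi_i=1$.

For $|y|\le2\e$, the connection $A$ is a pull-back of the instanton, so it extends to a $W^{1,p}$ connection on $P_\gamma$. The transition functions for different data are uniformly close on $\{\e\le|y|\le2\e\}$. We interpolate between them in this region, and thereby regard all $A$ as connections on one bundle. The curvature depends on $q$ and $q'$, but not on $q''$.

A dot will denote the derivative with respect to $(q,\sigma,b)$ in a direction of norm one. Every coefficient below is a smooth function of $q,q',\sigma,b$ and is affine in $q''$. Differentiating the explicit formulae does not worsen their decay, and the cancellations that we use hold identically in the data. Hence the pointwise bounds also hold for the dotted quantities, if $|\dot q''|$ is added to $|q''|$, and if $m_b$ is replaced by $1$ in a derivative with respect to $b$. In particular,
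\begin{equation}\label{Adot}
|\dot A-\varphi H_b\dot b|\le C\e^2r^{-3}.
\end{equation}

We use the norms
\begin{align*}
\|a\|_H^2&=\int_M|\nabla_Aa|^2+r^{-2}|a|^2,\\
\|a\|_X&=\e^{-1/2}\|a\|_H+\sum_{k=0}^2\|r^{1+k}\nabla_A^ka\|_{L^p},\\
\|f\|_Y&=\e^{-1/2}\|rf\|_{L^2}+\|r^3f\|_{L^p}.
\end{align*}
By the Sobolev inequality on balls of radius comparable to $r$,
\begin{equation}\label{sup}
r|a|+r^2|\nabla_Aa|\lesssim\|a\|_X.
\end{equation}
For $\tilde A=A+a$, we consider
\[\mathcal G(a)=D_{\tilde A}^*F_{\tilde A}+D_{\tilde A}\big(D_A^*a+\varphi(u_b+\sigma)\big)-\varphi H_b\big(h_b+[b,\sigma]\big).\]
The parameter $\sigma$ compensates for the constant gauge transformations. Let $f=\mathcal G(0)$.

\begin{proposition}\label{error}
We have $\|f\|_Y+\|\dot f\|_Y\lesssim\delta^{5/4}$.
\end{proposition}

\textbf{Proof.} Equivariance gives $H_b[b,\sigma]=D_B\sigma$. By (\ref{centre}), we may write
\begin{equation}\label{fsplit}
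f=\varphi_2f_1+\varphi_1f_2+f_\times+f_0+O(\delta^4),
\end{equation}
where
\begin{align*}
f_i&=D_{B+\alpha_i}^*F_{B+\alpha_i}-\varphi_iD_B^*F_B,\\
f_0&=D_A\big(\varphi(u_b+\sigma)\big)-\varphi D_B(u_b+\sigma),
\end{align*}
and $f_\times$ consists of the terms of $D_A^*F_A$ which involve both sheets.

Consider first the flat metric and $B=0$, without the cut-off at $r_0$. The mixed curvature $F(\partial_s,\cdot)$ is then the form $Z$ associated with $\e q'$. By Lemma \ref{ker}, $D^*F$ has no $ds$ component, and its normal part is $-D_sZ$. The true metric differs from the flat one by terms of order $|y|^2$, and $|B|\le Cm_b|y|$ in an adapted gauge. Let $\omega$ be $1$ plus the sum of $|q''|$ over the sheets. Then
\[|f_i|\le C\e^2r_i^{-3}\omega,\qquad|f_0|\le C\e^2r^{-3}.\]
On the support of $\varphi_i$ we have $|\alpha_i|\le C\e^2r_i^{-3}$ and $|\nabla\alpha_i|\le C\e^2(r_i^{-4}+r_i^{-2}\omega)$. No second derivatives of $\alpha_i$ occur in $f_\times$. Where $r_1\le r_2$, this gives
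\[|f_\times|\le C\e^4r_1^{-3}r_2^{-3}\,(r_1^{-1}+r_2\,\omega).\]
Now $\|\omega\|_{L^p(M)}\le C\delta^{-1}$. By H\"older's inequality, we may replace $\omega$ by $\delta^{-1}$ in integrals against powers of $r_i$ and $\rho$, at a cost absorbed in $\lesssim$. Also, $r_2$ is bounded below by a multiple of $\delta$ plus the distance to the crossing. Integration gives $\|rf\|_{L^2}\lesssim\delta^2$ and $\|r^3f\|_{L^p}\lesssim\delta^{3/2}$. The same argument applies to $\dot f$. \qed

\section{Estimates for the linearized operator}

For $\zeta\in\HH\times\HH$, let $Z_\zeta$ be the form on the fibre over $s$ associated with $z=\e q(s)$ and $\dot z=\e\zeta$, in an adapted gauge. Thus $|Z_\zeta|\le C\e^2r^{-3}|\zeta|$. For a $1$-form $a$, we define a function $\Pi a$ of $s$ by
\[\langle\Pi a(s),\zeta\rangle=\e^{-2}\int_{\R^4}\chi(|y|/\rho)\,\langle a,Z_\zeta\rangle\,dy,\]
using the Euclidean metric on the fibre. Let $\mathcal E$ be the space of all $a\in H^1$ with
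\[\Pi(g^{ss}a)=0,\qquad\int_M\langle a,\varphi H_bh\rangle=0\quad\text{for all }h\in\mathcal H.\]
For a function $c(s)$, define $W_c$ by $\int_M\langle a,W_c\rangle=\e^2\int\langle\Pi(g^{ss}a),c\rangle\,ds$. Up to a relative error of order $r^2$, we have $W_c=\chi(|y|/\rho)Z_c$. By (\ref{moments}), $\Pi W_c$ is a uniformly invertible matrix times $c$.

\begin{lemma}\label{coer}
For $a\in\mathcal E$, we have $\|a\|_H^2\le C|\log\delta|\int_M\langle\LL_Aa,a\rangle$.
\end{lemma}

\textbf{Proof.} Write $Q(a)=\int\langle\LL_Aa,a\rangle$. Choose cut-off functions with $\chi_1^2+\chi_2^2=1$, such that $\chi_1=1$ for $r\le\delta^{4/3}$, $\chi_1=0$ for $r\ge\delta^{7/6}$, and $|\nabla\chi_i|\le C(r|\log\delta|)^{-1}$. The forms $a_i=\chi_ia$ satisfy
\[Q(a)\ge Q(a_1)+Q(a_2)-C|\log\delta|^{-2}\|a\|_H^2.\]
On the support of $a_2$ we have $r|A|+r^2|F_A|\le C\delta^{1/8}$. The harmonic part of $a_2$ is at most $C\delta^{1/8}\|a\|_H$. Hodge theory and Hardy's inequality on each sheet give
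\[Q(a_2)\ge c\|a_2\|_H^2-C\delta^{1/8}\|a\|_H^2.\]

On the support of $a_1$, the restriction of $A$ to a fibre differs from the instanton by a bounded form, and $F_A$ differs from the instanton curvature by at most $C/r$. Apply Lemma \ref{ker} on each fibre, and Hardy's inequality to the $ds$ component. If $\|\cdot\|_s$ denotes the fibrewise analogue of $\|\cdot\|_H$, we obtain a function $\zeta(s)$ with
\[Q(a_1)\ge c\|\nabla_sa_1\|_{L^2}^2+c\int\|a_1-Z_\zeta\|_s^2\,ds-C\delta\|a\|_H^2.\]
Now insert $a=\chi_1Z_\zeta+\chi_1(a_1-Z_\zeta)+\chi_2a_2$ in the equation $\langle\Pi(g^{ss}a),\zeta\rangle=0$. On the disc $\{|y|\le\rho\}$, the $L^2$ norm of $rZ_\zeta$ is at most $C\e^2|\log\delta|^{1/2}|\zeta|$. Hence
\[|\zeta|^2\le C|\log\delta|\Big(\|a_1-Z_\zeta\|_s^2+\int_{|y|\le\rho}r^{-2}|a_2|^2\,dy\Big).\]
Since $\|Z_\zeta\|_s\le C|\zeta|$, it follows that
\[\|a\|_H^2\le C|\log\delta|\big(Q(a)+C|\log\delta|^{-2}\|a\|_H^2\big).\]
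The last term can be absorbed. \qed

\medskip
Let $n(s)^2=\int_{|y|\le\rho}(|\nabla_Aa|^2+r^{-2}|a|^2)\,dy$. Then
\begin{equation}\label{n}
\|n\|_{L^2}\le C\e^{1/2}\|a\|_X,\qquad\|n\|_{L^\infty}\lesssim\|a\|_X.
\end{equation}

\begin{lemma}\label{proj}
For $a\in\mathcal E$ we have $\Pi\LL_Aa=Sa$, where $Sa$ is a fibre integral involving only $a$ and $\nabla_Aa$. For all $a\in W^{2,p}$,
\[\|Sa\|_*+\|\dot Sa\|_*\lesssim\delta^{-1}\|a\|_X.\]
\end{lemma}

\textbf{Proof.} We eliminate the term $g^{ss}\nabla_s^2a$ by differentiating the constraint $\Pi(g^{ss}a)=0$ twice. Here we use $|\nabla_sZ_\zeta|\le C\e^2r^{-3}$ and $|\nabla_s^2Z_\zeta|\le C\e^2r^{-3}(r^{-1}+\omega)$ for a constant unit vector $\zeta$. The other second order terms are integrated by parts in $y$. The fibre operator annihilates $Z_\zeta$, so it leaves only terms in which the cut-off is differentiated. The metric, the background, the mixed curvature and the second sheet contribute lower order terms of size $|\nabla_Aa|+(r^{-1}+\omega)|a|$. Altogether,
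\[|Sa|\le C\int_{|y|\le\rho}\Big[\big(r^{-3}+\rho^{-4}\mathbf 1_{|y|\ge\rho/2}\big)\big(|\nabla_Aa|+r^{-1}|a|\big)+r^{-3}\omega|a|\Big]dy.\]
The first part is at most $C(\e^{-1}+\rho^{-2})\,n$. By (\ref{sup}), the second part has $L^p$ norm $O(\delta^{-1}\|a\|_X)$. The estimate follows from (\ref{n}). The kernel of $\dot S$ obeys the same bound. \qed

\begin{proposition}\label{linear}
For every $\tilde f\in L^p$ there are unique $a\in\mathcal E\cap W^{2,p}$, $c\in L^p$ and $h\in\mathcal H$ with
\[\LL_Aa=\tilde f+W_c+\varphi H_bh.\]
They satisfy
\[\|a\|_X+\e^{3/2}\|c\|_{L^2}+\e^2\|c\|_{L^p}+\e^{-1/2}|h|\lesssim\|\tilde f\|_Y.\]
\end{proposition}

\textbf{Proof.} Lemma \ref{coer} and the Lax-Milgram theorem give a unique weak solution, with multipliers $c\in H^{-1}$ and $h$, such that $\|a\|_H\lesssim\|r\tilde f\|_{L^2}$. Testing with forms supported outside the tube gives $|h|\lesssim\|r\tilde f\|_{L^2}$. Applying $\Pi$, we find
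\[\Pi W_c=Sa-\Pi\tilde f-\Pi(\varphi H_bh).\]
Hence $c\in L^2$ and $a\in W^{2,2}$. Then $n$ is bounded, so $c\in L^p$ and $a\in W^{2,p}$ by elliptic regularity. The same identity and Lemma \ref{proj} give
\[\e^{3/2}\|c\|_{L^2}+\e^2\|c\|_{L^p}\lesssim\|\tilde f\|_Y+\delta^{1/4}\|a\|_X.\]
On a ball of radius comparable to $r$, the rescaled connection is uniformly bounded in $W^{1,p}$ in a suitable gauge. Summing the interior estimates over such balls, we obtain
\[\|a\|_X\le C\big(\e^{-1/2}\|a\|_H+\|r^3\LL_Aa\|_{L^p}\big)\lesssim\|\tilde f\|_Y+\e^2\|c\|_{L^p}.\]
The last two inequalities give the result. \qed

\section{The nonlinear problem}

\begin{proposition}\label{nonlinear}
For all glueing data there are $a\in\mathcal E\cap W^{2,p}$, $c\in L^p$ and $h\in\mathcal H$, depending smoothly on the data, such that
\begin{equation}\label{eq}
\mathcal G(a)=W_c+\varphi H_bh,\qquad\|a\|_X+\|\dot a\|_X\lesssim\delta^{5/4}.
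\end{equation}
Moreover, $\Pi W_c=\Pi f+\mathcal R_1$, where $\|\mathcal R_1\|_*+\|\dot{\mathcal R}_1\|_*\lesssim\delta^{1/4}$.
\end{proposition}

\textbf{Proof.} We have $\mathcal G(a)=f+\LL_Aa+N(a)$, where $N(a)$ consists of $[a,\varphi(u_b+\sigma)]$, of terms bilinear in $a$ and $\nabla_Aa$, and of terms cubic in $a$. By (\ref{sup}), the map $N:X\to Y$ has Lipschitz constant $O(\delta^{1/16})$ on the ball $\|a\|_X\le\delta$. Propositions \ref{error} and \ref{linear} and the contraction principle give a solution with $\|a\|_X\lesssim\delta^{5/4}$. It is smooth in the data by the implicit function theorem.

Next we differentiate the equation. The terms $\dot f$, $\dot\LL_Aa$, $\dot N(a)$, $\dot W_c$ and $\varphi\dot H_bh$, in which $a,c,h$ are held fixed, have $Y$-norm $O(\delta^{5/4})$. The derivative $\dot a$ does not lie in $\mathcal E$, since $\Pi(g^{ss}\dot a)=-\dot\Pi(g^{ss}a)$. We correct it by a form $\chi(|y|/\rho)Z_\zeta$, where $\zeta$ is an invertible matrix times $\dot\Pi(g^{ss}a)$. The decay of $Z_\zeta$ gives
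\[\|\zeta\|_{L^2}+\e\|\zeta'\|_{L^2}\lesssim\|a\|_H,\qquad\sum_{k=0}^2\e^k\|\zeta^{(k)}\|_{L^p}\lesssim\|a\|_X.\]
So the correction has $X$-norm $O(\|a\|_X)$. The second constraint is restored in the same way, by a form supported outside the tube. Proposition \ref{linear} now gives the bound for $\dot a$, and $|h|+|\dot h|\lesssim\delta^2$.

Finally, $\mathcal R_1=Sa+\Pi N(a)-\Pi(\varphi H_bh)$. The first term is $O(\delta^{1/4})$ by Lemma \ref{proj}. We have $|\Pi N(a)|\lesssim\e^{-2}n^2+n$, so the second is $O(\delta^{1/2})$ by (\ref{n}). The third is $O(|h|)$. The derivatives are estimated by the same inequalities, using the bounds for $\dot a$ and $\dot h$. \qed

\section{The balancing condition}

Gradients of $\mathcal Q_B$ and $\mathcal W_B$ are taken with respect to $L^2(ds)$.

\begin{proposition}\label{balance}
We have
\[\Pi f=\nabla\mathcal Q_B(q)+\mathcal K_\delta(q)-4\pi^2(0,\sigma\psi)+\mathcal R_2.\]
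Here $\mathcal K_\delta(q)$ is a cubic polynomial in the values $\psi(s_j)$, $\psi(s_j')$. Its coefficients are bounded in $\|\cdot\|_*$, and they are within $C\delta^{1/2}$ in $H^{-1}$ of the coefficients of $\nabla(\mathcal W_B-\mathcal Q_B)$. In the norm $\|\cdot\|_*$, the remainder $\mathcal R_2$ and its derivatives in $(q,\sigma)$ are $O(\delta^{1/4})$, and its derivative in $b$ is $O(1)$.
\end{proposition}

\textbf{Proof.} We work on sheet $1$ in an adapted gauge, and treat the terms of (\ref{fsplit}) in turn.

\medskip
\emph{The term $f_1$.} The normal part of $f_1$ is
\[-D_sZ_{q'}+f_R+O\big(\e^2r^{-2}(1+|q''|)+m_b\,\e^2r^{-3}\big).\]
Here $f_R$ is the first variation of $D^*F$ for the product instanton under the quadratic term of the metric, with coefficients frozen at $s$.

Pairing $-D_sZ_{q'}$ with $Z_\zeta$ over $\R^4$ gives the Euler-Lagrange expression of $\frac12\int|Z_{q'}|^2$. Indeed, this is the nonconstant part of the energy in the flat metric, and $D^*F$ has no $ds$ component there. Similarly, pairing $f_R$ with $Z_\zeta$ gives the derivative in $q$ of the first variation of the energy. The stress tensor of a self-dual field vanishes in the fibre directions, and $g_{ss}=1-R(y,y)+\dots$, so this first variation is $-\frac14\int R(y,y)|F|^2$. By (\ref{moments}),
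\[\Pi f_1=\nabla\mathcal Q_B(q)+O\big((\e+\e^2\rho^{-2})(1+|q''|)+m_b\big).\]
The error has norm $O(\delta+m_b)=O(\delta^{1/4})$.

\medskip
\emph{The terms $f_2$ and $f_0$.} The bound for $f_2$ in Section 4 gives $\|\Pi(\varphi_1f_2)\|_*\lesssim\e^2\delta^{-1}\|\rho^{-2}\|_*\lesssim\delta$. By Lemma \ref{pair}, $\Pi f_0=-4\pi^2(0,\sigma\psi)+O(\delta+m_b)$.

\medskip
\emph{The term $f_\times$.} The part of $f_\times$ which is linear in $\beta=\alpha_2$ is
\[L_{B+\alpha_1}(\varphi_1\beta)-\varphi_1L_B\beta.\]
We replace the metric by the flat one, $B$ by $0$, and $B+\alpha_1$ by the product instanton with parameter $\e q(s)$. These changes, together with the terms of higher order in $\beta$, contribute $O(\delta)$ to $\|\Pi f_\times\|_*$. What remains is a first order operator $T\beta$ with $|T\beta|\le C\e^2(r^{-4}|\beta|+r^{-3}|\nabla\beta|)$.

Let $\beta^0$ be the instanton $I_{\e q(s_j')}$ on sheet $2$, with its parameter frozen at the crossing. Then $|\beta-\beta^0|\le C\e^2\rho^{-2}$ and $|\nabla(\beta-\beta^0)|\le C\e^2(\rho^{-3}+\rho^{-2}\omega)$. These bounds include the change between the two adapted gauges, which differs from the identity by at most $C\rho$. Hence
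\[\|\Pi T(\beta-\beta^0)\|_*\lesssim\e\|\rho^{-2}\|_*+\delta\lesssim\delta^{1/2}.\]
Next, we replace $\beta^0$ by its first order Taylor polynomial at $\gamma(s)$, and extend the integral to $\R^4$. The error is $O(\e^3\rho^{-5})$, which has norm $O(\delta^{1/2})$.

For affine $\beta$, the normal part of $T\beta$ is $L_I(\varphi_1\beta^\perp)+D(\varphi_1\partial_s\beta_s)$, where $I$ is the instanton on the fibre. Lemma \ref{pair} gives
\begin{equation}\label{kernel}
\langle\Pi T\beta,(\dot v,\dot\psi)\rangle=-2\pi^2\langle\dot\mu,d\beta\rangle-4\pi^2\langle(\partial_s\beta_s)\psi,\dot\psi\rangle,
\end{equation}
where $\dot\mu$ is the variation of $\mu(\psi)$. On the right, we replace $\psi(s)$ by $\psi(s_j)$, and $\beta^0$ by the Euclidean field $\e^2\alpha'$ of Lemma \ref{lines}. The relative error is at most $C(\rho+\e/\rho)$, which costs $O(\delta^{1/2})$ in norm.

We define $\mathcal K_\delta$ near $s_j$ as the resulting expression, and likewise near $s_j'$. Since $\e^2=\delta^3$, it has the form $\delta^{-1}k((s-s_j)/\delta)$, with $|k(\tau)|\le C(1+|\tau|)^{-4}$. The last term of (\ref{kernel}) has integral zero. By Lemma \ref{lines} and our choice of the separation, $\int k\,d\tau$ is the gradient of $-2\pi^2\kappa_jK(\bar\psi(s_j)\psi(s_j'))$ with respect to $\psi(s_j)$. This gives the properties of $\mathcal K_\delta$. All the expansions above can be differentiated in the data, as explained in Section 4. \qed

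\begin{proposition}\label{solve}
For each $|b|\le\delta^{1/8}$ there is a pair $(q,\sigma)$, depending smoothly on $b$, for which $c=0$ in (\ref{eq}). The derivative of $(q,\sigma)$ with respect to $b$ is $O(1)$, and
\begin{equation}\label{qest}
\|q-q_0\|_{H^1}\lesssim|b|+\delta^{1/4},\qquad\|\nabla\mathcal W_B(q)-4\pi^2(0,\sigma\psi)\|_{H^{-1}}\lesssim\delta^{1/4}.
\end{equation}
\end{proposition}

\textbf{Proof.} By Propositions \ref{nonlinear} and \ref{balance}, the equation $c=0$ reads
\[\nabla\mathcal Q_0(q)+\mathcal K_\delta(q)-4\pi^2(0,\sigma\psi)=\mathcal R,\]
where $\mathcal R$ and its derivative in $(q,\sigma)$ are $O(|b|+\delta^{1/4})$. The operator $\nabla\mathcal Q_0$ is invertible by condition (a). Let $q_1$ solve $\nabla\mathcal Q_0(q_1)=-\mathcal K_\delta(q_0)$. Then $\|q_1\|\le C$, which fixes $C_0$, and $\|q_1-q_0\|_{H^1}\le C\delta^{1/2}$. At $(q_1,0)$, the left hand side has norm at most $C\delta^{1/2}$.

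We require $q-q_1$ to be $L^2$-orthogonal to $\{0\}\times\g\lambda_0$. As a map from this subspace of $H^1$, times $\g$, into $H^{-1}$, the linearization of the left hand side is within $C\delta^{1/2}$ of
\[(\dot q,\dot\sigma)\mapsto\nabla^2\mathcal W_0(q_0)\,\dot q-4\pi^2(0,\dot\sigma\lambda_0).\]
This map is invertible by (\ref{split}). Since $L^1\subset H^{-1}$, the norm $\|\cdot\|_*$ of the image controls $\|\dot q\|_{C^0}+|\dot\sigma|$, and then the equation controls $\|\dot q''\|_*$. So the inverse is uniformly bounded from $\|\cdot\|_*$ to $\|\cdot\|$.

The second derivative of the left hand side is bounded. The contraction principle therefore gives a solution with $\|q-q_1\|+|\sigma|\lesssim|b|+\delta^{1/4}$, at which the linearization is invertible. The remaining statements follow from Proposition \ref{balance}. \qed

\medskip
Let $\tilde A_b=A+a$ be the resulting connection. It remains to choose $b$.

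\begin{proposition}\label{energy}
We have
\[E[\tilde A_b]=2\pi^2\ell+E[B]+\e^2\mathcal W_B(q)+O(\delta^2m_b+\e^2\delta^{1/2}).\]
\end{proposition}

\textbf{Proof.} Since $\|a\|_H\lesssim\delta^2$ and $\|rD_A^*F_A\|_{L^2}\lesssim\delta^2+m_b$, we have $E[\tilde A_b]=E[A]+O(\delta^4+\delta^2m_b)$. Write the energy density as
\[e(A)=e(B)+\sum_i\big(e(B+\alpha_i)-e(B)\big)+e_\times.\]
As in the proof of Proposition \ref{balance}, formula (\ref{moments}) shows that the sum integrates to $2\pi^2\ell+\e^2\mathcal Q_B(q)+O(\e^3+\e^2m_b)$.

Near a crossing, let $\mathcal T_1$ and $\mathcal T_2$ be the two parts of $\mathcal T$. On $\mathcal T_1$, the density $e_\times$ equals $\langle F_{B+\alpha_1},D_{B+\alpha_1}(\varphi_1\alpha_2)\rangle$, up to terms whose integral is
\[O\Big(\e^2\int(\e^2\rho^{-3})^2\,ds+\e^2m_b\Big)=O(\e^2\delta+\e^2m_b).\]
We integrate by parts. The interior term has the same size, by the bound for $f_1$. Outside the tubes, the terms which are at least cubic in the $\alpha_i$ contribute $O(\e^6\delta^{-5})=O(\e^2\delta)$. Up to these errors, $\int e_\times$ equals
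\[\int_{\partial\mathcal T_1}\langle\iota_nd\alpha_1,\alpha_2\rangle+\int_{\partial\mathcal T_2}\langle\iota_nd\alpha_2,\alpha_1\rangle+\int_{M\setminus\mathcal T}\langle d\alpha_1,d\alpha_2\rangle.\]
In this expression we replace $\alpha_1,\alpha_2$ by the Euclidean fields $\e^2\alpha,\e^2\alpha'$, at a cost of $O(\e^2\delta^{1/2})$. Since $d^*d\alpha'=0$, another integration by parts turns it into
\[\e^4\int_{\partial\mathcal T_1}\langle\iota_nd\alpha,\alpha'\rangle-\langle\iota_nd\alpha',\alpha\rangle.\]
This flux does not change when the tube shrinks. By (\ref{flux}) and Lemma \ref{lines}, it equals $-2\pi^2\e^2\kappa_jK(\bar\psi(s_j)\psi(s_j'))$. \qed

\begin{corollary}\label{min}
If $|b|=\delta^{1/8}$, then $E[\tilde A_b]>E[\tilde A_0]$.
\end{corollary}

\textbf{Proof.} For $b=0$, the estimate (\ref{qest}) gives $\mathcal W_0(q)=\mathcal W_0(q_0)+O(\delta^{1/2})$.

Now let $|b|=\delta^{1/8}$, and write $\psi=\lambda\theta$. Then $\|\theta-1\|_{H^1}\lesssim\delta^{1/8}$. Test the second estimate in (\ref{qest}) with variations of $\lambda$. The term containing $\sigma$ drops out, and (\ref{split}) gives $\|\nabla\mathcal U(\lambda)\|_{H^{-1}}\lesssim\delta^{1/4}$. Since $\lambda_0$ is nondegenerate, $\mathcal U(\lambda)=\mathcal U(\lambda_0)+O(\delta^{1/2})$.

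The last two terms of (\ref{split}) are at least $c\sum_j|\tau_j-1|^2$, where $\tau_j$ is the parallel transport of $B$ along $\gamma|_{[s_j,s_j']}$. By condition (c), this is at least $c|b|^2$. Hence $\mathcal W_B(q)\ge\mathcal W_0(q_0)+c\delta^{1/4}$. Finally, $E[B]-O(\delta^2m_b)\ge-O(\delta^4)$ and $\delta^4=\e^2\delta$. The claim follows from Proposition \ref{energy}. \qed

\begin{proposition}\label{critical}
If $b$ is a critical point of $E[\tilde A_b]$, then $\tilde A=\tilde A_b$ is a Yang-Mills connection.
\end{proposition}

\textbf{Proof.} Let $J=D_{\tilde A}^*F_{\tilde A}$. Since $c=0$, equation (\ref{eq}) has the form
\[J=\varphi H_bk-D_{\tilde A}u\]
for some $k\in\mathcal H$ and $u\in W^{1,p}$. By gauge invariance, $J$ is orthogonal to $D_{\tilde A}u$. By assumption, $J$ is orthogonal to the derivative of $\tilde A_b$ in the direction $k$. By (\ref{Adot}), (\ref{eq}) and Proposition \ref{solve}, this derivative differs from $\varphi H_bk$ by $O(\e|k|)$ in $L^2$. Consequently,
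\[\|J\|_{L^2}\lesssim\e|k|.\]
It suffices to show that $k=0$.

On the core $\{|y|\le\e\}$ we have $D_{\tilde A}u=-J$. On each fibre of the core, $\tilde A$ is close to an instanton, which is irreducible. Hence $\|u\|_{L^2}\le C\e\|J\|_{L^2}$ there, and the mean of $|u|$ over the core is $O(|k|)$. Moreover,
\[\int_Mr^{-3}|D_{\tilde A}u|\le C\e^{-1}\|J\|_{L^2}+C|k|\lesssim|k|.\]
Radial integration and Kato's inequality show that the mean of $|u|$ over the tube of radius $r_0$ is $O(|k|)$. The Poincar\'e inequality for $|u|$ then gives $\|u\|_{L^2}\lesssim|k|$.

Since $d^*k=0$, we have $|D_{\tilde A}^*(\varphi k)|\le C(|b|+\e^2r^{-3}+|a|)\,|k|$. It follows that
\[|k|^2\le C\int_M\langle J+D_{\tilde A}u,\varphi k\rangle\lesssim\delta^{1/8}|k|^2.\]
Thus $k=0$ and $J=0$. \qed

\medskip
\textbf{Proof of Theorem \ref{glue}.} Fix a small $\delta$, and let $g_*=g_\delta$. By Corollary \ref{min}, $E[\tilde A_b]$ has an interior minimum on the ball $|b|\le\delta^{1/8}$. (If $\mathcal H=0$, take $b=0$.) Proposition \ref{critical} gives a $W^{1,p}$ Yang-Mills connection on $P_\gamma$, which is smooth after a gauge transformation \cite{Uh}. It is irreducible, since its curvature spans $\g$ on the core. Its energy tends to $2\pi^2\ell$ as $\delta\to0$.

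For a nearby metric $g'$, we use $g'$ in the term $D_{\tilde A}^*F_{\tilde A}$ of $\mathcal G$, and leave everything else unchanged. The resulting map into $L^p$ is smooth in $g'\in C^1$. The system consisting of (\ref{eq}), the constraints and the equation $c=0$ has invertible linearization in $(a,c,h,q,\sigma)$ for every $b$. By the implicit function theorem and compactness of the ball, the family $\tilde A_b$ persists, and it varies continuously with $g'$ together with its derivative in $b$. The strict inequality of Corollary \ref{min} persists as well, and so do the estimates in the proof of Proposition \ref{critical}. We therefore obtain a solution for $g'$. \qed

\section{Construction of admissible geodesics}

Fix a class $\xi\in H_1(FM;\mathbb Z)$, and let $m=\max\{1,b_1(M)\}$. We shall choose distinct points $x_1,\dots,x_m$ with frames $\mathbf e_j$, define $\mathbf e_j'$ by (\ref{cross}), and join these frames in the order
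\begin{equation}\label{chain}
\mathbf e_1\to\mathbf e_1'\to\mathbf e_2\to\dots\to\mathbf e_m'\to\mathbf e_1.
\end{equation}
If the homology class of each path in $FM$ can be prescribed, we can arrange that condition (c) holds and that the total class is $\xi$.

\begin{proposition}\label{c1}
Every metric is a $C^1$ limit of metrics which have an arbitrarily long admissible geodesic in the class $\xi$.
\end{proposition}

\textbf{Proof.} Let $\eta>0$. Framed curves with constant defect of norm less than $\eta$ are the integral curves of a family of vector fields on $FM$. These fields preserve the volume. They span the vertical directions and the generator of the frame flow, and their brackets span the rest. A bracket generating family of volume preserving fields on a closed connected manifold is controllable in forward time \cite{Lo}. So any two frames are joined by a path with piecewise constant defect less than $\eta$. The same is true on every connected finite cover of $FM$.

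Let $\mathcal S\subset H_1(FM;\mathbb Z)$ be the semigroup of classes of such loops at a fixed frame. A loop of class $\zeta$ can be traversed backwards after changing the signs of $t$ and $e_0$. Joining the reversed loop to the base frame, we see that $\mathcal S$ contains $\zeta_0-N\zeta$ for a fixed $\zeta_0$ and all $N\ge1$. Hence a real linear functional which is nonnegative on $\mathcal S$ vanishes on $\mathcal S$. The convex cone generated by $\mathcal S$ is therefore a subspace, which implies that $\mathcal S$ is a group. By controllability on finite covers, $\mathcal S$ lies in no proper subgroup of finite index. Thus $\mathcal S=H_1(FM;\mathbb Z)$.

We can now realize (\ref{chain}) by a curve of any large length, with prescribed homology classes and with zero defect near the frames $\mathbf e_j$, $\mathbf e_j'$. After smoothing and a general position argument, there are no other self-intersections and the defect is less than $2\eta$. Lemma \ref{straight} removes the defect by a change of metric of $C^1$ norm at most $C\eta$.

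It remains to make $R$ negative along $\gamma$. We apply two conformal changes $e^{2w}g$. The first is $w=N|x|^2\chi(|x|/\varrho)$, in normal coordinates at each $x_j$. For large $N$ it makes the sectional curvature negative near $x_j$. The second is $w=N(s)|y|^2\chi(|y|/\varrho')$, where $N(s)\ge0$ vanishes near the double points and is large wherever $R$ is not yet negative. Both are $C^1$-small if $\varrho$ and $\varrho'$ are small. In both cases $\nabla w$ is tangent to $\gamma$, so the rescaled frame remains parallel. \qed

\medskip
For $C^\infty$ approximation, the defect must be much smaller than the radius of the tube in Lemma \ref{straight}. Negative curvature makes this possible.

\begin{proposition}\label{neg}
Every metric of negative sectional curvature is a $C^\infty$ limit of metrics which have an arbitrarily long admissible geodesic in the class $\xi$.
\end{proposition}

\textbf{Proof.} We may assume that the curvature is at most $-1$. We use two standard facts. First, if two rays from one point of the universal cover $\tilde M$ are at distance $\eta\le1$ at time $T\ge1$, their tangent vectors at time $t\le T$ are within $C\eta e^{t-T}$. Second, a broken geodesic with long edges and $k$ jumps of small size $\eta$ is shadowed by a geodesic segment with the same endpoints. The distance between the two curves, and the difference of their parallel transports, are at most $Ck\eta$.

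\medskip
\emph{Step 1: prescribing holonomy and homology.} The maximal abelian cover of $FM$ is a principal bundle over the unit tangent bundle. Its structure group $G$ has a bi-invariant metric. The identity component $G_0$ is $SO(4)$ or $\operatorname{Spin}(4)$, and $G/G_0=H_1(M;\mathbb Z)$. Parallel transport lifts to this cover and commutes with $G$.

Fix a null-homologous closed geodesic $\gamma_0$. A geodesic is \emph{homoclinic} if it is asymptotic to $\gamma_0$ in both time directions. Such geodesics arise by joining the negative endpoint of one lift of $\gamma_0$ to the positive endpoint of another. Take longer and longer segments of a homoclinic geodesic which begin and end near $\dot\gamma_0(0)$. Their monodromies lie in one coset of $G_0$, so a subsequence converges in $G$. Every coset is obtained in this way from infinitely many homoclinic geodesics.

Choose finitely many of them, with distinct images, whose classes generate $H_1(M;\mathbb Z)$ as a semigroup, and of which two have class zero. Let $\Lambda\subset M$ be their union with $\gamma_0$. Each contains an arc which is disjoint from the rest of $\Lambda$. Rotating the frame along this arc and applying Lemma \ref{straight}, we can change its limiting monodromy by any small element of $G_0$, while all these curves remain geodesics. Pairs which generate a dense subgroup are dense in $G_0\times G_0$ \cite{Au}. After a $C^\infty$-small change of metric, the limiting monodromies therefore generate a dense subsemigroup of $G$.

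Shadowing now gives the following statement. Let $c$ be a ray starting at $x$ which is forward asymptotic to $\gamma_0$, and let $c'$ be a ray ending at $x'$ which is backward asymptotic to $\gamma_0$. Prescribe frames over their tangent vectors at $x$ and $x'$, and a homology class of paths between these frames. Then there is a geodesic from $x$ to $x'$ which follows first $c$, then $\Lambda$, and then $c'$, and whose parallel transport realizes these data, all with arbitrarily small errors.

Fix a set $\mathcal X=\{x_1,\dots,x_m\}\subset M\setminus\Lambda$ and a small $t_0>0$.

\medskip
\emph{Step 2: most rays avoid $\mathcal X$.} Let $t_1\ge t_0$, and let $\eta$ be small. We claim that the rays from $x_j$ which come within $\eta$ of $\mathcal X$ during $[t_1,t_1+1]$ have angular measure at most $C\eta^4$, uniformly in $t_1$.

Consider the sphere of radius $t_1$ in $\tilde M$. The logarithm of the Jacobian of the exponential map is an integral of the mean curvatures of the smaller spheres. By the Riccati equation and the first fact above, these mean curvatures differ by at most $Ce^{t-t_1}$ along two rays whose endpoints are within distance $1$. Hence the Jacobian varies by a bounded factor on each unit ball of the sphere. The rays in question meet such a ball in a bounded number of discs of radius $C\eta$. This proves the claim.

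Now fix $\eta$ small, and sum over unit time intervals. For every $T$, the rays $c$ with
\begin{equation}\label{avoid}
\dist(c(t),\mathcal X)\ge\frac{\eta}{1+T-t}\qquad\text{for }t_0\le t\le T
\end{equation}
make up more than nine tenths of all rays from $x_j$. So we can choose the frame $\mathbf e_j$, depending on $T$, such that (\ref{avoid}) holds in the four directions given by its first two vectors and their negatives.

\medskip
\emph{Step 3: steering towards $\gamma_0$.} We claim that for each $\varrho>0$ there is $\eta'>0$ with the following property. If $T$ is large, every ray $c$ can be replaced by a ray from the same point which is within $\varrho$ of $c$ at time $T$ in $\tilde M$, is asymptotic to $\gamma_0$, and stays at distance at least $\eta'$ from $\mathcal X$ after time $T$.

Suppose not, and take a sequence of counterexamples with $T\to\infty$ and $\eta'\to0$. After applying deck transformations, the curves $c(T+\cdot)$ converge to a line $c_\infty$ in $\tilde M$, with negative endpoint $z_-$. Choose a lift of $\gamma_0$ whose positive endpoint is close to $c_\infty(+\infty)$. Following this lift for $N$ periods, and then a homoclinic geodesic of $\Lambda$, we obtain distinct endpoints $z_N$.

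For large $N$, the line from $z_-$ to $z_N$ passes within $\varrho/4$ of $c_\infty(0)$. From there on, it stays close to the preimage of $\Lambda$ outside a fixed compact set. This compact set contains only finitely many lifts of points of $\mathcal X$, and the lines are disjoint. So the forward part of one of them has positive distance from all these lifts. The rays from the original base points to this $z_N$ converge uniformly on the forward part, which is a contradiction. The same argument applies to $\gamma_0$ with the opposite orientation.

\medskip
\emph{Step 4: closing up.} Apply Step 3 to the $4m$ rays of Step 2, with $\varrho$ a small fixed multiple of $\eta$. For the negative directions, use the opposite orientation of $\gamma_0$. The initial directions change by at most $Ce^{-T}$. By (\ref{avoid}), the new rays stay at distance at least $c/T$ from $\mathcal X$ after time $t_0$.

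By Step 1, we can realize (\ref{chain}) by geodesic segments with parallel frames, in the prescribed homology classes, with errors at most $Ce^{-T}$ in the frames at their endpoints. Their union meets the ball of radius $c/2T$ about $x_j$ in exactly four radial arcs. Inside this ball, we interpolate to the two geodesics with the frames $\mathbf e_j$ and $\mathbf e_j'$. The defect is supported at distance comparable to $1/T$ from $x_j$, and its $C^k$ norm is at most $C_kT^{k+2}e^{-T}$.

Lemma \ref{straight}, with radius comparable to $1/T$, removes the defect by a change of metric which tends to zero in $C^\infty$ as $T\to\infty$. The resulting closed geodesic has finitely many other self-intersections, and we separate them by a further small change. The curvature remains negative, so the geodesic is admissible. Its length tends to infinity with $T$. \qed

\medskip
\textbf{Proof of Theorem \ref{main}.} Let $\mathcal O$ be the $C^1$ interior of the set of metrics with property (i). By Lemma \ref{bundles}, the bundle $P$ corresponds to a class $\xi\in H_1(FM;\mathbb Z)$. Apply Theorem \ref{glue} to admissible geodesics in this class with $2\pi^2\ell>E_0+1$. Then (ii) follows from Proposition \ref{c1}, and (iii) follows from Proposition \ref{neg}. \qed

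\medskip
\textbf{Proof of Corollary \ref{cor}.} There are countably many bundles, so the first statement follows from Baire's theorem. If $G$ is compact, simple and simply connected, the subgroup $SU(2)$ of a long root induces an isomorphism on $\pi_3$ and a surjection on $\pi_4$. Hence every bundle in the second statement reduces to a product of copies of $SU(2)$. Yang-Mills connections on the factors induce a Yang-Mills connection on the bundle. \qed

\end{document}
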